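# n-Fold Integer Programming with a Subquadratic Exponent in the Number of Linking Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve $n$-fold integer programs with $r$ linking constraints, $s$ local constraints per block and coefficients bounded by $\Delta$ in deterministic time $(rs\Delta)^{O(r^{3/2}s+s^2)}$, times a factor near-linear in the number of variables and polynomial in the bit length of the numbers. The best previous exponent was $O(r^2s+s^2)$. In particular, integer programs with $d$ constraints and bounded variables can be solved in time $(d\Delta)^{O(d^{3/2})}$ times a polynomial. This refutes the ILP hypothesis of Rohwedder and Węgrzycki.

## 1. Introduction

An *$n$-fold integer program* is

$$\min\Big\{F(x):\ \sum_{i=1}^n B_ix^i=b^0,\quad A_ix^i=b^i\ \ (1\le i\le n),\quad \underline x\le x\le \overline x,\quad x\in\mathbb Z^{nt}\Big\}.\tag{1}$$

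Here $A_i\in\mathbb Z^{s\times t}$ and $B_i\in\mathbb Z^{r\times t}$ have entries of absolute value at most $\Delta$, where $r,s\ge1$ and $\Delta\ge2$. The blocks $x^i$ are called *bricks*. The objective $F$ is a sum of univariate convex functions that are integral at integers. Let $\varphi$ bound the bit length of $nt$, of each right-hand side and variable bound, and of the values of these functions within the bounds. We assume that each function can be evaluated in time $\varphi^{O(1)}$.

### Previous results

De Loera, Hemmecke, Onn and Weismantel [1] proved that (1) is solvable in polynomial time for fixed blocks $A_i=A$, $B_i=B$, linear $F$ and $x\ge0$. The degree of their polynomial depends on $A$ and $B$. Hemmecke, Onn and Romanchuk [2] made the degree constant. Later work gave the following bounds.

| Source | Dependence on $r,s,\Delta$ | Dependence on $nt$ |
|---|---|---|
| Eisenbrand–Hunkenschröder–Klein [3], Koutecký–Levin–Onn [4] | $(rs\Delta)^{O(r^2s+rs^2)}$ | polynomial |
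| Eisenbrand et al. [5], separable convex $F$ | $(rs\Delta)^{O(r^2s+rs^2)}$ | near-linear |
| Jansen–Lassota–Rohwedder [6] | $(rs\Delta)^{O(r^2s+s^2)}$ | near-linear |
| Cslovjecsek et al. [7], strongly polynomial | $2^{O(rs^2)}(rs\Delta)^{O(r^2s+s^2)}$ | $(nt)^{1+o(1)}$ |

Every exponent in the table is quadratic in $r$. The same is true of the Eisenbrand–Weismantel bound $(d\Delta)^{O(d^2)}$ for *bounded integer programming* [8], the case with $d$ linking constraints and no local ones. Rohwedder and Węgrzycki [9] formulated the hypothesis that, for $\Delta=O(1)$, this case has no $2^{O(d^{2-\varepsilon})}\mathrm{poly}(n)$ algorithm for any $\varepsilon>0$.

Two recent lines of work obtain a linear exponent in special cases.

- Chen, Mao and Zhang [10, 11] solve bounded integer programming, for each fixed $d$, with dependence $O_{d,\varepsilon}(\Delta^{2d+\varepsilon})$ and slightly better. Their theorems leave the dependence on $d$ unspecified and do not cover local constraints.
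- For combinatorial $n$-fold programs without upper bounds, time $(nr\Delta)^{O(r)}$ times a polynomial is known; see [12] and its references. There $n$ appears in the base.

### New results

**Theorem 1.** Problem (1) can be solved deterministically in time
$$(rs\Delta)^{O(r^{3/2}s+s^2)}\cdot nt\cdot\varphi^{O(1)}.$$

The setting of [1] has no upper bounds. As in [1], one detects unboundedness by linear programming and imposes bounds of polynomial bit length. This gives the same parameter dependence, times a polynomial of absolute degree.

**Corollary 2.** Bounded integer programs with $d$ equations and $n$ variables can be solved in time $(d\Delta)^{O(d^{3/2})}n\varphi^{O(1)}$. In particular, the hypothesis of [9] is false. Closest String on $d$ strings over any alphabet can be solved in time $2^{O(d^{3/2}\log d)}$ times a polynomial, compared with $2^{O(d^2\log d)}$ in [13].

*Proof.* For the first statement take $s=t=1$ and $A_i=0$. For Closest String take $r=d$ and $s=1$. Each position is a brick that selects one of the letters occurring there, and a further brick holds slack variables for the distance constraints. ∎

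We do not obtain an exponent linear in $r$, and our algorithm is not strongly polynomial. For fixed $d$ and growing $\Delta$, the bounds of [10, 11] remain better than Corollary 2.

### Method and credit

We explore a search tree of depth about $\sqrt r$. Each node restricts the solution set, and along some branch the restricted set stays close to an optimal solution. On that branch, either a local search finds the optimum, or many short vectors are far apart in the word metric generated by the cheap moves. A sumset argument shows that the second outcome can occur only about $\sqrt r$ times. A packing argument bounds the total branching.

We use Graver augmentation as in [1–5] and the Steinitz lemma as in [8]. Three other themes appear in [10]: repairing errors with a reserve of cheap moves, adding coordinates that expose hidden additive structure, and charging the branching to regions in the epigraph of the fractional cost. Our packing argument is a form of economic cap covering [14]. Dissociated sets and Bohr sets are standard tools [15].

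## 2. Tools

We use the following published results. A sum of vectors is *conformal* if all summands lie in a common orthant.

- **Graver bound** [3]. If an integer matrix has $p$ rows and entries bounded by $\Delta$, every integer kernel vector is a conformal sum of integer kernel vectors of $\ell_1$-norm at most $(2p\Delta+1)^p$.
- **Steinitz lemma** [16]. Vectors of norm at most $1$ in a $D$-dimensional normed space that sum to zero can be ordered so that all prefix sums have norm at most $D$.
- **Integer Carathéodory** [17]. An integer kernel vector of a matrix with $p$ columns is a conformal sum of positive integer multiples of at most $2p$ Graver basis elements.
- **Cost reduction** [18]. A vector $c\in\mathbb Z^m$ can be replaced in polynomial time by one with entries of $O(m^3)$ bits that orders $\{0,1\}^m$ in the same way.
- The polynomial equivalence of optimization and separation for rational polyhedra [19], and the algorithm of [8] quoted above.

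**Lemma 3 (rounding).** Given $v_i\in\mathbb R^D$, $c_i\in\mathbb R$ and $\beta\in[0,1]$, there is an index set $S$ with $\sum_Sc_i\le\beta\sum c_i$ such that $\sum_Sv_i-\beta\sum v_i$ is a combination of at most $D$ of the $v_i$ with coefficients in $[-1,1]$.

*Proof.* Minimize $\sum c_i\zeta_i$ subject to $\sum\zeta_iv_i=\beta\sum v_i$ and $0\le\zeta_i\le1$. An optimal vertex has at most $D$ fractional entries. Round each in a direction that does not increase the cost. ∎

**Lemma 4.** Let $K=-K\subseteq\mathbb R^D$ be compact and convex.

(a) $|jK\cap\mathbb Z^D|\le(2j)^D|K\cap\mathbb Z^D|$ for every integer $j\ge1$.

(b) If all subset sums of $v_1,\dots,v_p$ lie in $K$, then some $v_i$ lies in $(2D/p)K$.

(c) If $U\subset\mathbb Z^D$ is finite and nonempty and $C=\operatorname{conv}(U-U)$, then $\operatorname{conv}U$ contains at least $|C\cap\mathbb Z^D|$ points of $\frac1{2(D+1)}\mathbb Z^D$.

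*Proof.* (a) Two lattice points of $jK$ that are congruent modulo $2j$ differ by $2j$ times a lattice point of $K$.

(b) Work in the span of $K$, with unit ball $K$. An Auerbach basis gives at most $D$ functionals $\phi_j$ of norm $1$ with $\|v\|\le\sum_j|\phi_j(v)|$. Splitting by sign gives $\sum_i|\phi_j(v_i)|\le2$. Hence $\sum_i\|v_i\|\le2D$.

(c) Take a simplex with vertices in $U$ of maximum volume in the affine hull of $U$. Every point of $U$ has barycentric coordinates in $[-1,1]$. Let $p$ be the average of a list of $D+1$ vertices in which each vertex occurs. Then $p+C/(2(D+1))$ lies in the simplex. ∎

Let $Z$ be a finite set with maps $u:Z\to\mathbb R^D$ and $c:Z\to\mathbb R$. Its *value function* $f(v)$ is the least expected cost of a distribution on $Z$ under which $u$ has mean $v$, and is $+\infty$ if there is no such distribution. It is polyhedral and convex. For a *price* $\pi\in\mathbb R^D$, define the nonnegative functions
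$$\bar c_\pi(z)=c(z)-\pi u(z)-\min_Z(c-\pi u),\qquad \bar f_\pi(v)=f(v)-\pi v-\min_Z(c-\pi u).$$
Put $\Pi(v,\gamma)=\{\pi:\bar f_\pi(v)\le\gamma\}$.

**Lemma 5 (central prices).** Let $v\in\operatorname{conv}u(Z)$, $\gamma>0$ and $\mu\ge1$, and let $\Omega\subseteq\operatorname{conv}u(Z)$ be finite. Put $\mu'=(D+2)(\mu+2)$. There is $\pi\in\Pi(v,\gamma)$ such that every $z$ with $u(z)\in\Omega$ and $\bar c_\pi(z)\le\mu\gamma$ satisfies:

(a) $\bar c_{\pi'}(z)\le\mu'\gamma$ for all $\pi'\in\Pi(v,\gamma)$;

(b) some distribution with mean $v$ and expected cost at most $f(v)+\gamma$ gives $z$ probability at least $1/(\mu'+1)$.

We call such a price *$\mu$-central at $(v,\gamma)$*.

*Proof.* Normalize to $v=0$ and $f(0)=0$, and put $R_\pi(p)=f(p)-\pi p$. Then $\Pi=\Pi(0,\gamma)$ consists of the prices with $R_\pi\ge-\gamma$ everywhere. For these prices, $\min_Z(c-\pi u)\in[-\gamma,0]$. The set $\Pi$ contains a subgradient $\pi_0$ of $f$ at $0$, for which $R_{\pi_0}\ge0$.

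Call $p\in\Omega$ *bad* if $R_{\pi_p}(p)\ge(D+1)(\mu+2)\gamma$ for some $\pi_p\in\Pi$. Choose any solution of the linear system
$$\pi\in\Pi,\qquad R_\pi(p)\ge(\mu+1)\gamma\quad\text{for all bad }p.\tag{2}$$
The centroid of the convex hull of $\pi_0$ and the $\pi_p$ is a solution. Indeed, a nonnegative affine function on a polytope of dimension at most $D$ has at least $1/(D+1)$ of its maximum value at the centroid. Apply this to $\pi\mapsto R_\pi(p)+\gamma$.

If $\bar c_\pi(z)\le\mu\gamma$, then $u(z)$ is not bad and $c(z)-f(u(z))\le\mu\gamma$. Thus $\bar c_{\pi'}(z)\le\mu\gamma+(D+1)(\mu+2)\gamma+\gamma$, which gives (a).

For (b), it suffices to show $f(-u(z)/\mu')\le\gamma-c(z)/\mu'$ and then mix with $z$. If this fails, some affine minorant $\pi'p-e$ of $f$, necessarily with $e\ge0$, satisfies $c(z)-\pi'u(z)>\mu'(\gamma+e)$. Then $(\gamma\pi'+e\pi_0)/(\gamma+e)$ lies in $\Pi$ and contradicts (a). ∎

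For a list $T=(\tau_1,\dots,\tau_\kappa)$ in $\mathbb Z^r$, define
$$|v|_T=\min\Big\{\max_i|j_i|:\ v=\sum_i j_i\tau_i,\ j_i\in\mathbb Z\Big\},$$
with $|0|_T=0$ and value $\infty$ if there is no representation. This function is symmetric and subadditive. For odd $q$, let $[j]$ be the residue of $j$ modulo $q$ in $(-q/2,q/2)$.

**Lemma 6 (characters).** Let $N\ge1$ and $\ell\ge2$ be integers. Suppose that $\kappa\le N^2$, $|v|_T>\ell$ and $q>\|v\|_\infty+\ell\sum_i\|\tau_i\|_\infty$. Then some $\theta\in\mathbb Z_q^r$ satisfies
$$|[\theta v]|\ge q/6,\qquad |[\theta v']|\le4N^3|v'|_T\,q/\ell\quad\text{for all }v'.$$

*Proof.* Put $p=\lfloor\ell/2\rfloor$. Let $\nu$ be the law in $\mathbb Z_q^r$ of $\sum_i(j_i+j_i')\tau_i$, where all $j_i,j'_i$ are independent and uniform on $\{0,\dots,p-1\}$. Let $\nu_i$ be the law with $j_i$ omitted.

The sum $j_i+j_i'$ has probability at least $1/(2p)$ at each of $p$ consecutive integers. Hence $\nu$ pointwise dominates half of a translate of $\nu_i$, and
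$$\|\nu-\nu(\cdot-\tau_i)\|_2^2=p^{-2}\|\nu_i-\nu_i(\cdot-p\tau_i)\|_2^2\le2p^{-2}\|\nu_i\|_2^2\le8p^{-2}\|\nu\|_2^2.$$
By hypothesis, $\nu$ and $\nu(\cdot-v)$ have disjoint supports. Draw $\theta$ with probability proportional to $|\hat\nu(\theta)|^2$. Plancherel's identity shows that
$$\cos(2\pi\theta v/q)+\frac{p^2}{16N^2}\sum_i\big|1-e^{2\pi\mathrm i\,\theta\tau_i/q}\big|^2$$
has expectation at most $1/2$. Fix $\theta$ for which it is at most $1/2$. Then $|[\theta v]|\ge q/6$, and the sum over $i$ is at most $24N^2/p^2$. Since $|1-e^{2\pi\mathrm i j/q}|\ge4|[j]|/q$ and $p\ge\ell/3$, we get $|[\theta\tau_i]|\le4Nq/\ell$. Subadditivity finishes the proof. ∎

**Lemma 7 (chains).** Let $X_1,\dots,X_k\subseteq[-J,J]^r\cap\mathbb Z^r$ each have at least $L$ points. Suppose that symmetric subadditive functions $\nu_a$ satisfy $\nu_a(v-v')>2k$ for distinct $v,v'\in X_a$, and $\nu_a\le1$ on $X_{a'}$ for $a'>a$. Then $L^k\le(2kJ+1)^r$.

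*Proof.* The sums $v_1+\dots+v_k$ with $v_a\in X_a$ are distinct. If two were equal, applying $\nu_a$ at the first index where the summands differ would give $\nu_a(v_a-v_a')\le2k$. ∎

## 3. Reduction to a core problem

Put
$$k=\lceil\sqrt r\,\rceil,\quad G=(2s\Delta+1)^s,\quad h=G^4,\quad Q=2khG,\quad N=2rs\Delta Q=(rs\Delta)^{O(s)}.$$

The *core problem* has $m$ items, partitioned into bricks. Each item has a local column in $\mathbb Z^s$ and a linking column in $\mathbb Z^r$, both with entries bounded by $\Delta$, and an integer cost. Let $B$ be the matrix of linking columns. Let $X$ be the set of $z\in\{0,1\}^m$ whose selected local columns sum to zero in each brick. The task is
$$\min\{cz:\ z\in X,\ Bz=0\}.$$
Both $m$ and the bit length of $c$ are $N^{O(r)}$.

A *move* is an integer vector supported in one brick and lying in the kernel of its local matrix. It is *elementary* if its $\ell_1$-norm is at most $G$. By the Graver bound, the difference of two points of $X$ is a sum of elementary moves with disjoint supports.

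**Theorem 8.** The core problem can be solved in time $N^{O(r^{3/2}+s)}$.

*Proof of Theorem 1 from Theorem 8.* Decompose a Graver element of (1) into local kernel vectors of norm at most $G$, and apply the Graver bound to their linking images. This shows that its $\ell_1$-norm is at most $M=G(2r\Delta G+1)^r=N^{O(r)}$.

Let $x$ be feasible. Increments of a separable convex function are superadditive on conformal sums. By integer Carathéodory, some feasible multiple of a Graver element therefore closes a $1/(2nt)$ fraction of the optimality gap. By convexity, rounding the multiplier down to a power of two $\alpha$ loses at most a factor of two.

Fix $\alpha$. For each variable $j$, each sign and each $1\le i\le M$ with $x_j\pm i\alpha$ within bounds, create an item. It has the signed column of variable $j$ and cost
$$F_j(x_j\pm i\alpha)-F_j(x_j\pm(i-1)\alpha).$$
By convexity, a feasible selection of items gives a feasible step whose objective change is at most the cost of the selection. Every feasible step that is $\alpha$ times a Graver element is represented, with equal cost, by at most $M$ items.

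In each brick, keep the $M$ cheapest items of each column. For each $v\in[-G\Delta,G\Delta]^r\cap\mathbb Z^r$, keep the $M$ bricks with the cheapest elementary selection having linking sum $v$. A selection of at most $M$ items can be moved to the retained items at no extra cost: first exchange items with equal columns, then move each elementary part in a discarded brick to an unused retained brick. Only $N^{O(r)}$ items remain. After cost reduction, this is a core problem.

Solve it for each of the $O(\varphi)$ values of $\alpha$ and apply the best step. After $O(nt\varphi)$ rounds, $x$ is optimal. For each $\alpha$, maintain the two kinds of rankings above in balanced search trees. A round changes only $N^{O(r)}$ variables, and the cheapest elementary selections of a changed brick are recomputed by dynamic programming over partial sums. Updates therefore cost $N^{O(r+s)}\varphi^{O(1)}$ per round, and initialization costs $nt$ times this.

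To find an initial feasible point, start from $\underline x$, add positive and negative slack columns as in [1], and minimize the total slack by the same algorithm. ∎

The rest of the paper proves Theorem 8.

**Parameters.** The symbol $\mathsf P$ denotes a power of $N$ with an absolute exponent, which may change from line to line. Put $J=N^{C_1}$ and $\Gamma=N^{C_2}$ for large absolute integers $C_1$ and $C_2$, chosen in that order. The exponents hidden in $\mathsf P$ depend on neither. Define
$$L=(2kJ+2)^k,\qquad \ell_a=L\Gamma^{k+1-a},\qquad q=2\Gamma\ell_0+1,$$
$$\eta_a=N^7q/\ell_a,\qquad w_a=\Gamma^{a+1}L\ell_0\qquad(0\le a\le k).$$
All of these are $N^{O(k)}$. We have $L^k>(2kJ+1)^r$ and
$$\mathsf PJL\,\eta_a<q,\qquad \mathsf P\,\ell_{a+1}\eta_a<q,\qquad \mathsf PL\ell_0<w_0.\tag{3}$$

Put $\Xi=(2rq)^{2r}$ and replace $c_j$ by $c_j(2\Xi+1)^{m+1}+(2\Xi+1)^j$. An optimum for the new costs is optimal for the old ones, and
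$$c\zeta\ne0\quad\text{for all nonzero }\zeta\in\mathbb Z^m\text{ with }\|\zeta\|_\infty\le\Xi.\tag{4}$$
A *scale* is a power of two between $1/(20(2r+1)\Xi)$ and $128\|c\|_1$. There are $N^{O(r)}$ scales. Fix an optimal solution $x^*$.

## 4. Charts

The nodes of the search tree are *charts*. A chart of depth $a$ consists of the following data.

- A set $Y\subseteq X$ that is a product over the bricks, a *center* $y\in Y$, and a set $I$ of *body items*.
- A list $\Theta$ of fewer than $k$ vectors $\theta\in\mathbb Z_q^r$, each with a tolerance $\eta_\theta\le\eta_a$. We put $D=r+|\Theta|\le2r$.
- A *step set* $S\subseteq[-Q\Delta,Q\Delta]^r\cap\mathbb Z^r$ with $|[\theta v]|\le\eta_\theta$ for all $v\in S$ and $\theta\in\Theta$.
- A *lift* $u:Y\to\mathbb Z^D$, a point $o\in\mathbb Z^D$, and a polytope $K=-K\subset\mathbb R^D$.
- A function $\rho(z)=\alpha cz-\pi u(z)+\text{const}$ on $Y$, with $\alpha\ge0$ and $\rho\ge\rho(y)=0$.

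A *$Y$-move at $z\in Y$* is a move $g$ with $\|g\|_1\le Q$ and $z+g\in Y$. For any move $g$, put
$$\lambda(g)=\big(Bg,\ ([\theta Bg])_{\theta\in\Theta}\big).$$
For a function $\Phi=\alpha c-\pi u+\text{const}$, put $\Phi\langle g\rangle=\alpha cg-\pi\lambda(g)$. A point $z\in X$ is *between* $z_1$ and $z_2$ if each of its coordinates agrees with $z_1$ or with $z_2$. We require three properties.

**(C1)** If $z\in Y$ and $z'\in X$ agree outside $I$, then $z'\in Y$. In each brick, two points of $Y$ differ in at most $2ha$ items outside $I$.

**(C2)** Every $Y$-move $g$ at a point $z\in Y$ satisfies
$$u(z+g)-u(z)=\lambda(g)\in K/w_a,\qquad Bg\in S,\qquad |\rho\langle g\rangle|\le1/w_a.$$

**(C3)** If $z_1,z_2\in Y$ agree with $y$ outside one common brick and $\rho(z_1)+\rho(z_2)\le1/(Q^5w_a)$, then every point between them lies in $Y$.

By (C2), $\Phi\langle g\rangle$ is the increment of $\Phi$ along a $Y$-move $g$, wherever the move is applied.

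A chart is *good* if some $\tilde x\in Y$ satisfies
$$\|\tilde x-x^*\|_1\le w_a,\qquad\rho(\tilde x)\le1,\qquad u(\tilde x)\in o+K.$$

The root has $Y=X$, $y=0$, all items in $I$, empty $\Theta$, $u(z)=Bz$, $o=0$ and $\rho=0$. Its step set is $[-Q\Delta,Q\Delta]^r\cap\mathbb Z^r$, and $K=w_0[-Q\Delta,Q\Delta]^r$. It is a good chart.

**Slots.** Each body item is a *slot*. In each brick, all non-body items together form one more slot, the *head*. By (C1), a $Y$-move at $z$ is also a $Y$-move at every point of $Y$ that agrees with $z$ on the slots the move meets. In particular, slot-disjoint $Y$-moves can be applied in any combination.

**Pieces.** For $z,z'\in Y$, split $z'-z$ into disjoint elementary moves and, in each brick, merge those meeting the head. We call the results the *pieces* of $z'-z$. By (C1), they are slot-disjoint $Y$-moves at $z$.

**The window.** The *window* $W$ of a chart is the set of endpoints of walks from $0$ with steps in $S$ whose vertices all satisfy
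$$\|v\|_\infty\le J,\qquad |[\theta v]|\le J\eta_\theta\quad(\theta\in\Theta).$$

## 5. The algorithm

Consider a chart of depth $a<k$. Write $w=w_a$, $\ell=\ell_{a+1}$ and $\delta=1/(N^8w)$. Let $f$ be the value function of $Y$, and put
$$\Omega=(o+N^{10}K)\cap\mathbb Z^D\cap\operatorname{conv}u(Y).$$
A *candidate* is a pair $(v,\gamma)$ with $v\in\Omega$ and $\gamma$ a scale. Perform Steps 1–4 for every candidate.

**Step 1: price.** Compute a $10$-central price $\pi$ at $(v,\gamma)$ for $Y$ and $\Omega$. Put
$$U=\{p\in\Omega:\bar f_\pi(p)\le16\gamma\},\qquad C=\operatorname{conv}(U-U).$$
Note that $v\in U$. The *core* of the candidate is $(15v+\operatorname{conv}U)/16$. Put $\rho^*=\rho+\bar c_\pi/\gamma$, let $y'$ minimize $\rho^*$ over $Y$, and put $\sigma=\rho^*-\rho^*(y')\ge0$. A *cheap move* is a $Y$-move $g$ at $y'$ with $\sigma\langle g\rangle\le\delta$.

**Step 2: local search.** If there is a feasible solution within Hamming distance $4Qw$ of $y'$, record a feasible solution at least as good as all such solutions.

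**Step 3: freezing.** Freeze all slots met by the following moves, in order. A move is *free* if it meets no frozen slot.

- **(F1)** The pieces $g$ of $y'-y$ with $\rho\langle g\rangle>\delta$.
- **(F2)** A maximal slot-disjoint family of $Y$-moves at $y'$ with $\bar c_\pi\langle g\rangle<-\delta\gamma$.
- **(F3)** A maximal slot-disjoint family of cheap moves with $\lambda(g)\notin(2D/w)C$.
- **(F4)** The moves of $4N^3w+1$ successive *batches*. A batch is a maximal slot-disjoint family of currently free cheap moves whose images $Bg$ have pairwise distinct subset sums. It may be empty.

A batch has at most $N^2$ moves, because $2^{N^2}>(2N^3+1)^r$. By maximality, the image of any cheap move that is still free after a batch is a $\{0,\pm1\}$-combination of that batch's images. Let $T$ be the list of images of the last batch.

**Step 4: acceptance.** Greedily find a maximal subset of $W$ with pairwise $|\cdot|_T$-distances greater than $2k\ell$. *Accept* the candidate if this subset has at least $L$ points.

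**Step 5: selection.** For each scale, select a maximal family of accepted candidates with pairwise disjoint cores. For each selected candidate, construct a child as below and process it recursively.

The algorithm returns the best recorded solution.

### Constructing a child

**Characters.** Put $S'=\{p\in S:|p|_T\le Q^4\}$ and start with $\Theta'=\Theta$. While the window defined by $S'$ and $\Theta'$ contains a point $p$ with $|p|_T>\ell$, append to $\Theta'$ the vector $\theta$ given by Lemma 6 for $p$, with tolerance $\eta_{a+1}$. Each new $\theta$ satisfies
$$|p'|_T\le Q^4\ \Longrightarrow\ |[\theta p']|\le\eta_{a+1}.\tag{5}$$

**Body.** Let $\mathcal G$ be the set of free elementary $Y$-moves $g$ at $y'$ with $\sigma\langle g\rangle\le\delta/G$. Let $e_j$ be the signed unit vector that flips item $j$ in $y'$. The *type* of $j$ is its local column with this sign.

In each brick, run $G$ rounds. In each round and for each type, choose, if possible, a member of $\mathcal G$ that contains an item of that type and avoids all items of moves chosen in earlier rounds. Call the chosen moves *anchors*. There are at most $G$ types, so the anchors use at most $G^3$ items per brick.

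Let $I^*$ be the union of the supports of the members of $\mathcal G$ that avoid all anchors. Put $I'=I\cap I^*$.

**Solution set.** Call a move $g$ *$j$-small* if
$$\sigma\langle g\rangle\le j\delta,\qquad\lambda(g)\in j\,\frac{2D}{w}\,C,\qquad |Bg|_T\le j,\qquad|[\theta Bg]|\le j\eta_\theta\quad(\theta\in\Theta).$$
Here $\lambda$ and $\Theta$ are those of the parent. By (3), residues do not wrap around for $j\le\mathsf P$, so in this range smallness adds under sums of moves. If $g$ is a free cheap move, then both $g$ and $-g$ are $1$-small.

Let $Y'$ consist of the $z\in Y$ that satisfy the following in each brick.

1. The point $z$ agrees with $y'$ on the frozen slots.
2. It differs from $y'$ in at most $h$ items outside $I^*$.
3. In this brick, $z-y'=p+\xi$, where $p$ is a $Q$-small move whose restriction to $I'$ has $\ell_1$-norm at most $Q$, and $\xi$ is a move supported on $I'$.

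**Remaining data.** The center is $y'$. The lift $u'$ extends $u$ by one coordinate for each new $\theta$, as constructed in Proposition 13. With $\Lambda=qmw_k$, put
$$\rho'=\frac{\sigma}{Q^4\delta w_{a+1}},\qquad o'=(v,0),\qquad K'=\Gamma^2C\times[-\Lambda,\Lambda]^{|\Theta'|-|\Theta|}.$$

## 6. The construction is valid

**Lemma 9.** Along a branch, fewer than $k$ vectors $\theta$ are appended. No candidate is accepted at depth $k-1$.

*Proof.* The window only shrinks along a branch.

When $\theta$ is appended, the current window contains a walk along which $|[\theta\,\cdot]|$ rises from $0$ to at least $q/6$, in steps of at most $\eta_\theta$. By (3), the walk contains $L$ points whose values differ pairwise by more than $2kJ\eta_\theta$. On every later window, $|[\theta\,\cdot]|\le J\eta_\theta$. Thus $k$ appended vectors would contradict Lemma 7, applied with $\nu=|[\theta\,\cdot]|/(J\eta_\theta)$.

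Likewise, an acceptance supplies $L$ window points with pairwise $|\cdot|_T$-distances greater than $2k\ell$. On the window of the child and of all its descendants, $|\cdot|_T\le\ell$. Thus $k$ successive acceptances would contradict Lemma 7, applied with $\nu=|\cdot|_T/\ell$. ∎

**Lemma 10.** Suppose $z_1,z_2\in Y$ differ from $y'$ only in unfrozen slots of one common brick, and $\sigma(z_1)+\sigma(z_2)\le\delta$. Then every $z$ between them lies in $Y$ and satisfies $\sigma(z)\le\sigma(z_1)+\sigma(z_2)$.

*Proof.* It suffices to prove that $z_1+g\in Y$ whenever $g$ is elementary and $z_1+g$ is between $z_1$ and $z_2$. By symmetry $z_2-g\in Y$ then holds too, and the pair $(z_1+g,z_2-g)$ has the same total $\sigma$. Repeating this over the elementary parts of $z-z_1$ proves both claims.

If $g$ is supported on $I$, use (C1). Otherwise the head of this brick is unfrozen.

For $i=1,2$, delete from $z_i-y'$ all pieces that meet neither the head nor the support of $g$. This changes only body items outside the support of $g$, so by (C1) it suffices to treat the new pair. Each $z_i-y'$ now has at most $G+1$ pieces. They are free, and they are cheap because all pieces have nonnegative $\sigma$-increment. By (F2), each has $\rho$-increment at most $2\delta$.

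Next consider the pieces of $y'-y$ used in (F1). Keep those that meet the head of this brick or the support of some $z_i-y'$, and let $e$ be the sum of all the others. At most $2(G+1)Q+1$ pieces are kept. Each meets an unfrozen slot, so its $\rho$-increment is at most $\delta$.

The points $z_1-e$ and $z_2-e$ lie in $Y$ and agree with $y$ outside this brick. Their total $\rho$ is at most
$$2\big(2(G+1)Q+1+2(G+1)\big)\delta\le Q^2\delta\le\frac1{Q^5w}.$$
By (C3), $z_1-e+g\in Y$. By (C1) and the product structure, $z_1+g\in Y$. ∎

**Lemma 11.** If a move $\xi$ is supported on $I^*$ and $\|\xi\|_1\le3Q^2$, then $\pm\xi$ are $3G^2\|\xi\|_1$-small.

*Proof.* Consider at most $G$ members of $\mathcal G$ in one brick with disjoint supports. By repeated use of Lemma 10, applying all of them to $y'$ gives a point of $Y$ with $\sigma\le\delta$. By one more use, every elementary move that flips only items in their supports is free and cheap. Such a move is therefore $1$-small with either sign.

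Let $j\in I^*$, and let $g_j\in\mathcal G$ contain $j$ and avoid the anchors. Since $g_j$ was available in every round, each round chose an anchor containing an item $j'$ of the same type as $j$. The previous paragraph applies to $g_j$ and to $g_j-e_j+e_{j'}$. Hence $\pm(e_j-e_{j'})$ are $2$-small.

Now take a move $e_{j_1}+\dots+e_{j_p}$ with $p\le G$ and all $j_i\in I^*$, repetitions allowed. Replace $j_i$ by an anchor item of the same type from round $i$. The result is an elementary move within at most $G$ disjoint anchors. Thus the original move is $(2G+1)$-small with either sign.

Finally, add $g_j$ to $\xi$ once for each unit $-e_j$ in $\xi$. The result is a nonnegative combination of the $e_j$ with $j\in I^*$, of norm at most $(G+1)\|\xi\|_1$. It splits into at most that many moves of the kind just treated. The claim follows from $(G+1)(2G+1)+1\le3G^2$. ∎

**Lemma 12.** If $z\in Y$ and all pieces of $z-y'$ are free with $\sigma$-increment at most $\delta/G$, then $z\in Y'$.

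*Proof.* Condition 1 is clear. By Lemma 10, the elementary parts of the pieces belong to $\mathcal G$. In each brick, at most $G^3$ of them meet an anchor, and the others are supported on $I^*$. This gives condition 2. At most $2hk$ of them contain an item outside $I'$. Their sum is a valid $p$ in condition 3. ∎

**Proposition 13.** The child is a chart of depth $a+1$.

*Proof.* **(C1).** Conditions 1–3 are unaffected by changes on $I'$. In each brick, two points of $Y'$ differ in at most $2ha$ items outside $I$ and at most $2h$ items outside $I^*$.

**(C3).** The hypothesis gives $\sigma(z_1)+\sigma(z_2)\le\delta/Q$. Apply Lemma 10 and then Lemma 12.

**(C2).** Let $z\in Y'$ have the representation $p+\xi$ in some brick. Then $\|p\|_1\le2Q$. Let $p^*$ be the sum of the pieces of $z-y'$ in this brick, taken in the parent chart, that contain an item outside $I'$. Then $\sigma\langle p^*\rangle\ge0$, and $p^*-p$ is supported on $I'$ with norm at most $3Q^2$. Lemma 11 gives $\sigma\langle p\rangle\ge-9G^2Q^2\delta$. The other conditions for smallness are symmetric, so $-p$ is $9G^2Q^2$-small.

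Let $g$ be a $Y'$-move at $z$ in this brick, and let $z+g$ have the representation $p'+\xi'$. Then
$$g=p'-p+(\xi'-\xi),\qquad\|\xi'-\xi\|_1\le5Q.\tag{6}$$
Since $Q+9G^2Q^2+15G^2Q\le Q^4$, the move $g$ is $Q^4$-small. By symmetry, so is $-g$. This gives $Bg\in S'$, $|\rho'\langle g\rangle|\le1/w_{a+1}$ and $\lambda'(g)\in K'/w_{a+1}$.

It remains to construct the lift coordinate for each new $\theta$. In a brick, choose a basis among the local columns of $I'$. Let $\omega$ be a nonzero maximal minor of this basis, with $\omega=1$ if the basis is empty. Then $|\omega|\le G$. For each nonbasic $j\in I'$, Cramer's rule gives a move $\xi^{(j)}$ of norm at most $(s+1)G\le Q$, supported on $j$ and the basis, whose $j$-th entry is $\omega$. Every move $\xi$ supported on $I'$ satisfies $\omega\xi=\sum_j\xi_j\xi^{(j)}$. Define the linear function
$$\psi(\xi)=\omega^{-1}\sum_j\xi_j\,[\theta B\xi^{(j)}].$$
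If $\|\xi\|_1\le5Q$, then $\omega\psi(\xi)-\omega[\theta B\xi]$ is a multiple of $q$. By Lemma 11, (5) and (3), its absolute value is less than $q$. Hence $\psi(\xi)=[\theta B\xi]$ for such $\xi$.

Let $u'_\theta(z)$ be the sum over the bricks of $[\theta Bp]+\psi(\xi)$. By (5) and (6), its increment along a $Y'$-move $g$ is $[\theta Bg]$. The case $g=0$ shows that it does not depend on the representation. It vanishes at $y'$, so summing over pieces shows that it is an integer of absolute value at most $qm$. ∎

## 7. Running time

**Number of charts.** Give a chart the weight
$$|K\cap\mathbb Z^D|\,(2\Lambda+1)^{k-|\Theta|}\ \ge1.$$
Since $\Lambda=N^{O(r)}$, the root has weight $N^{O(rk)}$.

At a fixed scale, the selected cores are disjoint subsets of $o+N^{10}K$. By Lemma 4(c), each contains at least $|C\cap\mathbb Z^D|$ points of $\frac1{32(D+1)}\mathbb Z^D$. Two applications of Lemma 4(a) give
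$$\sum_{\text{selected}}|\Gamma^2C\cap\mathbb Z^D|\le N^{O(r)}\sum_{\text{selected}}|C\cap\mathbb Z^D|\le N^{O(r)}|K\cap\mathbb Z^D|.$$
There are $N^{O(r)}$ scales. So the children of a chart have total weight at most $N^{O(r)}$ times its weight. By Lemma 9 the depth is less than $k$, and the tree has $N^{O(rk)}$ charts.

**Finding moves.** Given $z\in Y$, a brick and a target image, we can find a $Y$-move at $z$ with that image and minimum cost $cg$ in time $N^{O(r+s)}$. We may also forbid items, require an item, or lower the bound on the norm.

To do so, order the items so that the nested non-body sets along the branch are prefixes. Run a dynamic program over the items, never flipping a frozen one. Its state records the local and linking sums of the flips, their number, and one counter per level for condition 2. There are $N^{O(r+s)}$ states.

At the end of each prefix, check condition 3 for that level. Given the sums on the prefix, this condition is an upper bound on the cost of the prefix, because $c$ has a positive coefficient in $\sigma$. The bound is precomputed by a similar dynamic program for the part of $p$ on $I'$. It therefore suffices to keep the cheapest partial move in each state.

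Every test on a move in Step 3 and in the construction of $I^*$ consists of restrictions on items, a condition on $Bg$, and an upper bound on $cg$ that depends on $Bg$. The routine handles all of them.

**Optimizing over $Y$.** To minimize $\alpha c-\pi u$ with $\alpha\ge0$, repeatedly apply the best $Y$-move. The difference to an optimum has at most $m$ pieces, so each step closes a $1/m$ fraction of the gap. By [19], we can then evaluate $f$, identify the bad points in Lemma 5, and solve (2). These linear programs have at most $D+1$ variables and coefficients of bit length $N^{O(r)}$, independently of the bit lengths of earlier prices. The function $\rho$ combines at most $k$ such prices.

**Step 2.** For each brick and each linking image of sup norm at most $4Qw\Delta$, find a change of $y'$ in that brick with that image that is at least as good as every such change of at most $4Qw$ items.

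- If $s\le r$, use dynamic programming over bounded local and linking partial sums, in time $N^{O(rk)}$.
- If $s>r$, use [8] on the $r+s$ equations, in time $N^{O(s)}$ per image.

Then combine the bricks by dynamic programming over linking sums of sup norm at most $4Qw\Delta$.

**Everything else.** By induction, the first $r$ coordinates of $K$ are bounded by $N^{O(k)}$, and the fewer than $k$ remaining ones by $N^{O(r)}$. Thus $\Omega$ lies in a box with $N^{O(rk)}$ lattice points. Windows, the required values of $|\cdot|_T$, and the vectors $\theta$ are found by enumeration or dynamic programming in time $N^{O(rk)}$. Membership and disjointness tests for polytopes are linear programs of that size.

The total time is $N^{O(rk+s)}=N^{O(r^{3/2}+s)}$.

## 8. Correctness

The root is good and the tree is finite. Theorem 8 therefore follows from the next statement.

**Proposition 14.** At a good chart, either Step 2 records an optimal solution or some child is good.

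We first record a fact that will be used twice.

**Lemma 15.** For a candidate, suppose that $\hat x\in Y$ satisfies $u(\hat x)\in o+3K$ and $\rho^*(\hat x)\le9$. Let $\mathcal F$ be a slot-disjoint family of at most $1/\delta$ cheap moves. Then some $z_0\in Y$ agrees with $y'$ on their slots, and applying any subfamily of $\mathcal F$ to $z_0$ gives a point with $u\in\Omega$ and $\bar c_\pi\le10\gamma$.

*Proof.* Obtain $z_0$ from $\hat x$ by undoing the at most $Q/\delta$ pieces of $\hat x-y'$ that meet those slots. This does not increase $\rho^*$. A subfamily of $\mathcal F$ then increases $\rho^*$ by at most $1$. By (C2), the lift lies in $o+(3+(Q+1)N^8)K$. ∎

We now prove Proposition 14. Let $\tilde x$ witness that the chart is good.

### 8.1 Choosing a candidate

Call a slot *blocked* if $\tilde x$ and $x^*$ differ on it. There are at most $w$ blocked slots. Let $Y^\circ$ be the set of points of $Y$ that agree with $\tilde x$ on all blocked slots. Applying any set of pieces between two points of $Y^\circ$ gives a point of $Y^\circ$. We mark quantities defined from $Y^\circ$ with a circle.

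If $z\in Y^\circ$ and $Bz=B\tilde x$, then $x^*+z-\tilde x$ is feasible. Hence
$$z\in Y^\circ,\quad Bz=B\tilde x\quad\Longrightarrow\quad cz\ge c\tilde x.\tag{7}$$

For each scale $\gamma$, let $\pi_\gamma$ be an $N^2$-central price for $Y^\circ$ at $(u(\tilde x),\gamma/64)$, with $u(Y^\circ)$ as the finite set in Lemma 5. Take the least scale $\gamma$ for which some $x^\circ\in Y^\circ$ satisfies
$$\|x^\circ-\tilde x\|_1\le w_0,\qquad\bar c^{\,\circ}_{\pi_\gamma}(x^\circ)\le\gamma.\tag{8}$$
The largest scale qualifies with $x^\circ=\tilde x$, since $\bar c^{\,\circ}_{\pi_\gamma}(\tilde x)\le\|c\|_1+\gamma/64$.

Let $z$ minimize $c-\pi_\gamma u$ over $Y$. Obtain $\hat x$ from $x^\circ$ by applying the at most $w$ pieces of $z-x^\circ$ that meet blocked slots. The other pieces can be applied to $x^\circ$ within $Y^\circ$, so together they lower $c-\pi_\gamma u$ by at most $\gamma$. Applied to $\hat x$, they lead to $z$. Thus $\bar c_{\pi_\gamma}(\hat x)\le\gamma$.

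The point $\hat x$ is reached from $\tilde x$ by at most $2w$ $Y$-moves. With $v=u(\hat x)$, we obtain
$$\|\hat x-x^*\|_1\le3Qw,\quad\rho(\hat x)\le3,\quad v\in o+3K,\quad c\hat x-f(v)\le\gamma,\quad\pi_\gamma\in\Pi(v,\gamma).\tag{9}$$
So $(v,\gamma)$ is a candidate. Its price $\pi$ satisfies $\bar c_\pi(\hat x)\le2\gamma$, and hence $\rho^*(\hat x)\le5$.

### 8.2 At the smallest scale, local search succeeds

Suppose $\gamma$ is the smallest scale. For each piece $g$ of $\hat x-y'$, both $y'$ and $y'+g$ have $\rho^*\le5$. Therefore $|cg-\pi\lambda(g)|\le5\gamma$.

If there were $D+1$ pieces $g_i$, Cramer's rule would give a nontrivial integer relation $\sum j_i\lambda(g_i)=0$ with $|j_i|\le\Xi$. Then
$$\Big|c\sum j_ig_i\Big|\le5(D+1)\Xi\gamma<1.$$
The left side is an integer and the $g_i$ have disjoint supports, so this contradicts (4). Hence $\|x^*-y'\|_1\le3Qw+DQ\le4Qw$, and Step 2 records an optimum.

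### 8.3 At any other scale, the candidate is accepted

Put $\varepsilon=\gamma/32$ and $\Phi=\bar c^{\,\circ}_{\pi_{\gamma/2}}$. By the minimality of $\gamma$,
$$\Phi(z)>16\varepsilon\quad\text{for all }z\in Y^\circ\text{ with }\|z-\tilde x\|_1\le w_0.\tag{10}$$
Measure lifted vectors in the norm
$$\|(p,\psi)\|=\max\Big\{\|p\|_\infty,\ \max_{\theta\in\Theta}|\psi_\theta|/\eta_\theta\Big\}.$$
Every $Y$-move $g$ has $\|\lambda(g)\|\le N$.

**Gadgets.** Divide the first $4N^3w$ batches into $2Nw$ groups of $2N^2$ batches, called *gadgets*. In each gadget, assign a different batch to each signed vector $\pm\tau$ with $\tau\in T$. By (F4), that batch contains disjoint subfamilies $\mathcal F^+$ and $\mathcal F^-$ with
$$\pm\tau=\sum_{g\in\mathcal F^+}Bg-\sum_{g\in\mathcal F^-}Bg.$$
In the *resting state*, the moves of $\mathcal F^-$ are applied. The corresponding *switch* undoes them and applies $\mathcal F^+$. The switches of $j$ gadgets can change the linking sum by any vector $p$ with $|p|_T\le j$. Gadgets are slot-disjoint, and each occupies at most $\mathsf P$ slots.

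These batches contain at most $4N^5w\le1/\delta$ moves. Lemma 15 gives a point $z\in Y$ with all gadgets at rest such that, for every sum $e$ of distinct switches, $u(z+e)\in\Omega$ and $\bar c_\pi(z+e)\le10\gamma$. Since $\pi$ is central and $\pi_\gamma\in\Pi(v,\gamma)$, Lemma 5(a) gives
$$\bar c_{\pi_\gamma}(z+e)\le12(D+2)\gamma.$$

**Moving the gadgets into $Y^\circ$.** Let $y^\circ$ minimize $c-\pi_\gamma u$ over $Y^\circ$. Apply to $z$ the pieces of $y^\circ-z$ that meet blocked slots, obtaining $z^\circ\in Y^\circ$. The remaining pieces lead from $z^\circ$ to $y^\circ$ and can also be applied to $z$. Thus $\bar c^{\,\circ}_{\pi_\gamma}(z^\circ)\le\bar c_{\pi_\gamma}(z)$.

Discard the gadgets that contain a blocked slot or share a slot with an applied piece. At most $(Q+1)w$ are discarded, so at least $Nw$ remain. For every sum $e$ of their switches, $z^\circ+e\in Y^\circ$ and
$$\bar c^{\,\circ}_{\pi_\gamma}(z^\circ+e)\le\bar c_{\pi_\gamma}(z+e)\le N^2\gamma/64.$$
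Apply Lemma 5 to $\pi_\gamma$, using $\pi_{\gamma/2}\in\Pi^\circ(u(\tilde x),\gamma/128)$. It has two consequences.

1. We have $\Phi(z^\circ+e)\le\mathsf P\gamma$ for all such $e$. Hence the positive $\Phi$-increments of all switches sum to at most $\mathsf P\gamma$. After discarding half of the gadgets, those of each remaining gadget sum to at most $\mathsf P\gamma/w$.
2. Some distribution on $Y^\circ$ has mean lift $u(\tilde x)$, has mean $\Phi$ at most $\gamma/64+\gamma/128\le\varepsilon$, and gives $z^\circ$ probability at least $\beta=1/\mathsf P$.

**Rounding the distribution.** We use the following *thinning* operation. Given the pieces between two points, say that two gadgets conflict if one piece meets slots of both. Each gadget conflicts with at most $\mathsf P$ others, so we can keep a conflict-free $1/\mathsf P$ fraction. For each kept gadget, merge all pieces meeting its slots into one *marked block*, which may be empty. Every other piece is an unmarked block. Each block has at most $\mathsf P$ items.

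Write the distribution as weight $\beta$ on $z^\circ$ plus weight $1-\beta$ on another distribution. By Carathéodory's theorem, we may assume that the latter has at most $D+2$ support points. Combine these points two at a time, applying Lemma 3 to the pieces between them. This gives $z_1\in Y^\circ$ whose lift is within $\mathsf P$ of the mean of that distribution and whose $\Phi$-value is at most its mean.

Thin with respect to $z^\circ-z_1$. Apply Lemma 3 with fraction $\beta$ to the blocks, using their lifted increments, one more coordinate indicating a mark, and their $\Phi$-increments as costs. Applying the chosen blocks to $z_1$ gives $z^*\in Y^\circ$ with
$$\|u(z^*)-u(\tilde x)\|\le\mathsf P,\qquad\Phi(z^*)\le\varepsilon,\tag{11}$$
in which at least $w/\mathsf P$ gadgets are at rest.

Thin these gadgets with respect to $z^*-\tilde x$. This splits $z^*-\tilde x$ into blocks, at least $w/\mathsf P$ of them marked. Any set of blocks can be applied to $\tilde x$ within $Y^\circ$. After that, the switches belonging to the applied marked blocks are available.

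**Ordering the blocks.** Call the positive part of a block's $\Phi$-increment its *loss* and the negative part its *gain*. Undoing all blocks with positive loss in $z^*$ leaves $\Phi\ge0$. By (11), the total loss is therefore at most $\varepsilon$.

Put $w'=\lfloor w_0/\mathsf P\rfloor$, so that any $w'$ blocks have at most $w_0$ items. By (10) and (11), the total gain outside any set of at most $w'$ blocks is at least $15\varepsilon$. Cap each gain at $15\varepsilon/w'$. The capped gains still sum to at least $15\varepsilon$: either $w'$ blocks reach the cap, or the blocks below the cap suffice.

Give each block the vector consisting of its lifted increment, its capped gain divided by the cap, and its mark indicator. Subtract the mean of these vectors and apply the Steinitz lemma. In the resulting order, every prefix sum is within $\mathsf P$ of its proportional share of the total. By (11), the lifted increment of every prefix has norm at most $\mathsf P$. This remains true when blocks are applied one piece at a time. Since $J\ge\mathsf P$, the linking sum of every prefix lies in $W$.

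Cut the order into $2L$ intervals whose numbers of blocks differ by at most one. There are at least $w/\mathsf P\ge2L$ blocks, so each interval contains at least a $1/(4L)$ fraction of them. By (3), each interval has gain at least
$$\frac{15\varepsilon}{4L}-\frac{\mathsf P\varepsilon}{w'}\ge\frac{7\varepsilon}{2L}$$
and contains at least $4k\ell$ marked blocks.

Let $H(j)$ be the total loss in the first $j$ intervals minus $2\varepsilon j/L$. Then $H(0)=0$ and $H(2L)\le-3\varepsilon$, and $H$ falls by at most $2\varepsilon/L$ per step. So $H$ reaches a new minimum at no fewer than $L$ indices. For any two such indices $i<j$, the blocks in intervals $i+1,\dots,j$ have total $\Phi$-increment at most
$$(j-i)\Big(\frac{2\varepsilon}L-\frac{7\varepsilon}{2L}\Big)\le-\frac\varepsilon L.$$

**The exchange.** Let $p_i,p_j\in W$ be the linking sums of the corresponding prefixes, and suppose that $|p_j-p_i|_T\le4k\ell$. Apply the blocks in intervals $i+1,\dots,j$ to $\tilde x$. Use $4k\ell$ of their gadgets to cancel the change in the linking sum. The resulting point $z'\in Y^\circ$ satisfies $Bz'=B\tilde x$ and, by (3),
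$$\Phi(z')-\Phi(\tilde x)\le-\varepsilon/L+4k\ell\,\mathsf P\gamma/w<0.$$

By (C2), each $\theta$-coordinate of $u(z')-u(\tilde x)$ is congruent modulo $q$ to $\theta B(z'-\tilde x)=0$. Its absolute value is at most $\mathsf P\ell\eta_a<q$, so it is zero. Hence $u(z')=u(\tilde x)$, and so $cz'<c\tilde x$. This contradicts (7).

Therefore $W$ contains $L$ points with pairwise $|\cdot|_T$-distances greater than $4k\ell$. Each is within $2k\ell$ of a member of the maximal set found in Step 4, and no two are within $2k\ell$ of the same member. So the candidate is accepted.

### 8.4 A selected candidate has a good child

By maximality in Step 5, the core of $(v,\gamma)$ meets the core of a selected candidate $(v',\gamma)$. Let $\pi'$ be the price of the latter. Write a common point as $p=(15v+v_1)/16$, with $v_1$ in the convex hull of the set $U$ of $(v,\gamma)$. The quantity
$$\frac{15f(v)+f(v_1)}{16}-f(p)$$
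is unchanged when an affine function is added to $f$. Evaluating it with $\bar f_\pi$ shows that it is at most $2\gamma$. Since $p$ lies in the selected core, $\bar f_{\pi'}(p)\le2\gamma$. Evaluating the same quantity with $\bar f_{\pi'}$ now gives $\frac{15}{16}\bar f_{\pi'}(v)\le4\gamma$. By (9), $\bar c_{\pi'}(\hat x)\le6\gamma$.

From here on, $y',\rho^*,\sigma,U,C$ and the frozen slots refer to the selected candidate. We have $\rho^*(y')\le\rho^*(\hat x)\le9$. We count the moves used in Step 3.

- Each of (F1) and (F2) uses at most $9/\delta$ moves, because $\rho$ and $\bar c_{\pi'}$ are nonnegative on $Y$.
- Step (F3) uses fewer than $w$ moves. Otherwise, by Lemma 15, all subset sums of the lifts of $w$ of them would lie in $U-U$. Lemma 4(b) would then put one lift in $(2D/w)C$.
- Step (F4) uses at most $1/\delta$ moves.

So at most $20Q/\delta$ slots are frozen.

Obtain $\tilde x'$ from $\hat x$ by undoing every piece of $\hat x-y'$ that meets a frozen slot or has $\sigma$-increment greater than $\delta/G$. At most $(20Q+9G)/\delta\le N^{10}w$ pieces are undone. By Lemma 12, $\tilde x'\in Y'$. Moreover,
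$$\|\tilde x'-x^*\|_1\le3Qw+QN^{10}w\le w_{a+1},\qquad\rho'(\tilde x')\le\frac9{Q^4\delta w_{a+1}}\le1.$$

Finally, divide the undone pieces into at most $N^{10}$ groups of at most $w$ pieces. Undoing any one group in $\hat x$ gives a point with $\rho^*\le9$ and lift in $o+4K$, so its lift lies in $U$. Since $u(\hat x)\in U$, each group has lifted sum in $C$. Hence
$$u(\tilde x')\in v'+(N^{10}+1)C\subseteq v'+\Gamma^2C.$$
The new coordinates of $u'(\tilde x')$ have absolute value at most $qm\le\Lambda$. Thus $u'(\tilde x')\in o'+K'$, and the child is good.

This proves Proposition 14, and with it Theorems 8 and 1. ∎
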